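\documentclass[11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}

\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fZ}{\mathfrak{Z}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\hH}{\mathrm{H}}
\newcommand{\rR}{\mathrm{R}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\et}{\text{\'et}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Ext}{Ext}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{pr}[equation]{Proposition}
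\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{construction}[equation]{Construction}
\newtheorem{rem}[equation]{Remark}
\newtheorem{question}[equation]{Question}

\title[Rigid-analytic threefolds with the cohomology of $S^3\times S^3$]{Rigid-analytic threefolds with the rational cohomology of $S^3\times S^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every sufficiently large prime $p$, we construct infinitely many smooth proper rigid-analytic threefolds over finite extensions of $\QQ_p$ whose de Rham and \'etale Betti numbers are those of $S^3\times S^3$. They have trivial canonical bundle and no deformations. They are obtained by gluing two rational threefolds along a nodal supersingular K3 surface and deforming the result to characteristic zero.
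\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is concerned with how small the cohomology of a smooth proper $p$-adic rigid-analytic space can be. For compact complex manifolds, the basic examples are given by the following classical result.

\begin{thm}[Hopf, Calabi--Eckmann \cite{CE}]\label{thm:CE}
For all $a,b\geq 0$, the manifold $S^{2a+1}\times S^{2b+1}$ carries a complex structure.
\end{thm}

The case $a=0$ has a well-known $p$-adic counterpart, the Hopf variety $(\bA^{b+1}\smallsetminus 0)/p^{\ZZ}$. Several other non-K\"ahler surfaces can be imitated in the same way, see \cite{Ueno}.

For $a,b\geq 1$ the situation is different. Calabi and Eckmann divide $(\CC^{a+1}\smallsetminus 0)\times(\CC^{b+1}\smallsetminus 0)$ by the flow $t\mapsto(e^t,e^{it})$, which has no $p$-adic meaning. Moreover, their manifolds have $b_1=0$ and $h^{0,1}=1$ \cite[Appendix Two]{Hirzebruch}. No smooth proper $p$-adic rigid-analytic space has these invariants, because its Hodge-to-de Rham spectral sequence degenerates \cite[Corollary 1.8]{Scholze}. This leaves the question whether the Betti numbers of a Calabi--Eckmann manifold can be realized $p$-adically by some other construction. We answer it in dimension three, for all but finitely many $p$.

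\begin{thm}[Propositions \ref{pr:hodge} and \ref{pr:etale}]\label{thm:main}
For every sufficiently large prime $p$, there is a smooth proper rigid-analytic threefold $X$ over a finite extension $K$ of $\QQ_p$ with the following properties.
\begin{enumerate}
\item The spaces $\hH^i_{\dR}(X/K)$ and $\hH^i_{\et}(X_{\CC_p},\QQ_\ell)$, for every prime $\ell$ including $\ell=p$, have dimensions $1,0,0,2,0,0,1$ for $i=0,\dots,6$.
\item The canonical bundle of $X$ is trivial, and $\hH^j(X,T_X)=0$ for all $j$.
\end{enumerate}
For each such $p$, these threefolds fall into infinitely many isomorphism classes over $\CC_p$.
\end{thm}

In particular, $\hH^3_{\et}(X_{\CC_p},\QQ_p)$ is a two-dimensional de Rham representation whose Hodge filtration jumps at $0$ and $3$, as for a rigid Calabi--Yau threefold. However, $X$ is not algebraic, since $b_2(X)=0$. We are not aware of an earlier example in the literature of a smooth proper rigid-analytic space of positive dimension with $b_1=b_2=0$.

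The closest complex relatives of $X$ are the threefolds of Clemens and Friedman \cite{Friedman86,Friedman91}, which also have trivial canonical bundle and $b_2=0$. Lu and Tian \cite{LuTian} used their method to realize the connected sum of $m$ copies of $S^3\times S^3$ for every $m\geq 2$. The method cannot reach $m=1$, because it starts from a Calabi--Yau threefold and increases $b_3$.

We obtain $m=1$ by an arithmetic mechanism. We construct a one-parameter family of threefolds with $b_2=0$ and $b_3=4$, and show that it must contain a member with a node.

\begin{thm}[Corollary \ref{cor:family} and Proposition \ref{pr:node}]\label{thm:family-intro}
For every sufficiently large $p$, there are a finite field $k$ of characteristic $p$ and a proper flat formal scheme $\fZ$ over $W(k)[[q]]$ with the following properties. Its closed fiber is a union of two smooth rational threefolds that meet in a supersingular K3 surface with one node. For some non-zero $q_0\in pW(k)$, the rigid-analytic fiber of $\fZ$ at $q=q_0$ has exactly one singular point, which is a node.
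\end{thm}

The threefold $X$ is a small resolution of this fiber.

Theorem \ref{thm:main} says nothing about small primes or about higher dimensions. It is also a statement about rational cohomology: we do not compute the fundamental group of $X$, and the examples are distinguished from each other by torsion. Thus the following remains open.

\begin{question}
Is there, for every $p$, a simply connected smooth proper rigid-analytic threefold over $\CC_p$ with the $\ZZ_\ell$-cohomology of $S^3\times S^3$ for all $\ell$? Which other products of two odd-dimensional spheres occur?
\end{question}

\subsection*{Idea of the proof}
Suppose that two smooth threefolds $Y_1,Y_2$ contain the same K3 surface $D$ as an anticanonical divisor, with mutually inverse normal bundles. Kawamata and Namikawa \cite{KN} showed how to smooth $Y_1\cup_DY_2$ by logarithmic deformation theory, see also \cite{Tyurin}. Hashimoto and Sano \cite{HS} used non-projective gluings of this kind to produce non-K\"ahler threefolds with large $b_2$.

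Assume that $b_1(Y_i)=b_3(Y_i)=0$, and that $\hH^2(Y_1)$ and $\hH^2(Y_2)$ together span a subspace of dimension $\rho$ in $\hH^2(D)$. Then a smoothing has
\[
b_2=b_2(Y_1)+b_2(Y_2)-\rho-1,\qquad b_3=2(22-\rho).
\]
We arrange $b_2(Y_1)=10$, $b_2(Y_2)=11$ and $\rho=20$ by building $Y_1$ and $Y_2$ from two different elliptic fibrations on $D$. This gives $b_2=0$ and $b_3=4$. One cannot do better in this way, because $\rho\leq 20$ in characteristic zero.

In characteristic $p$, a supersingular K3 surface has room for a smooth rational curve orthogonal to all twenty classes. We contract this curve, so that $D$ has a node, and we prove that $Y_1\cup_DY_2$ is still unobstructed. Near the node, its deformation is modeled on
\[
xy=q,\qquad x+y+uv+w^2=t.
\]
This is the Seiberg--Witten geometry of \cite{KLMVW}, and it is singular when $4q=t^2$. The constant $t$ is divisible by $p$. It is non-zero, since otherwise we would get a K3 surface of Picard number at least $21$ in characteristic zero. Hence the singular fiber lies inside the $p$-adic disc on which the family is defined, away from its center. Resolving this fiber lowers $b_3$ to $2$.

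Both ingredients have been used before to construct non-liftable threefolds in characteristic $p$: supersingular K3 surfaces by Schr\"oer \cite{Schroer}, and nodes that appear only modulo $p$ by Schoen \cite{Schoen} and by Cynk and van Straten \cite{CvS}.

\section{Recollections on K3 surfaces}

We use \cite{Huybrechts} as a general reference. Let $S$ be a K3 surface over an algebraically closed field of characteristic $p>3$. We need the following facts.
\begin{enumerate}
\item[(K1)] $\hH^0(S,T_S)=\hH^0(S,\Omega^1_S)=0$ \cite{RS}.
\item[(K2)] The Chern class map $\Pic(S)/p\to\hH^2_{\dR}(S)$ is injective, see \cite[Proposition 1.4]{Deligne} or \cite[Corollary 1.4]{Ogus}.
\item[(K3)] If $\Pic(S)$ has rank $22$, then its discriminant group is $(\ZZ/p)^{2\sigma}$ for some $\sigma\geq1$, see \cite{Artin} and \cite[Chapter 17]{Huybrechts}. So the radical of the intersection form on $\Pic(S)/p$ has dimension $2\sigma$.
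\end{enumerate}

Let $\phi\colon S\to\PP^1$ be an elliptic fibration with fiber class $f$ and a section $O$. Contracting the fiber components disjoint from $O$ gives the Weierstrass model $D$. It is a divisor of class $\cO(3)\otimes\cO_{\PP^1}(12)$ in the threefold
\begin{equation}\label{eq:bundle}
\PP\bigl(\cO\oplus\cO(-4)\oplus\cO(-6)\bigr)\to\PP^1.
\end{equation}
This class is anticanonical, and $\cO(1)$ restricts to $3O$ on $D$. So the normal bundle of $D$ has class $9O+12f$.

\section{A supersingular K3 surface with two elliptic fibrations}

\subsection{Marked K3 surfaces}
Let $\Lambda_0$ be the even lattice with basis $f_1,f_2,s_1,s_2,r$ and Gram matrix
\[
\begin{pmatrix}
0&2&1&1&0\\
2&0&2&1&0\\
1&2&-2&1&0\\
1&1&1&-2&0\\
0&0&0&0&-2
\end{pmatrix}.
\]
For a vector $e$ in a lattice containing $\Lambda_0$, write $\bar e$ for its projection to $\langle f_1,f_2\rangle^\perp\otimes\QQ$. Then
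\begin{equation}\label{eq:norms}
e^2=(e\cdot f_1)(e\cdot f_2)+\bar e^{\,2},\qquad -(a\bar s_1+b\bar s_2+cr)^2=4a^2+ab+3b^2+2c^2.
\end{equation}
In particular, $\Lambda_0$ has signature $(1,4)$.

\begin{defn}
Let $S$ be a K3 surface over an algebraically closed field of characteristic $\neq2,3$. A \emph{marking} of $S$ is an isometric embedding $\Lambda_0\subset\Pic(S)$ such that
\begin{enumerate}
\item $r$ is the class of a smooth rational curve $R$, and
\item for $i=1,2$, the class $f_i$ is the fiber class of an elliptic fibration $\phi_i$ with exactly one reducible fiber, which consists of $R$ and one other component.
\end{enumerate}
\end{defn}

\begin{lemma}\label{lem:sections}
On a marked K3 surface, every class $e$ with $e^2=-2$, $e\cdot f_i=1$ and $e\cdot r=0$ is the class of a section of $\phi_i$ disjoint from $R$.
\end{lemma}
\begin{proof}
The class $e$ is effective by Riemann--Roch. So $e=P+af_i+br$ for a section $P$ and integers $a,b$. From $e\cdot r=0$ we get $P\cdot R=2b$. Since $P\cdot R\in\{0,1\}$, this forces $b=0$. Then $e^2=-2$ gives $a=0$.
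\end{proof}

We identify sections with their classes. Here is the configuration that we need.

\begin{pr}\label{pr:config}
For every sufficiently large prime $p$, there are a marked K3 surface $S$ over $\overline{\FF}_p$ of Picard number $22$, sections $O_1,P_1,\dots,P_8$ of $\phi_1$, and sections $O_2,Q_1,\dots,Q_9$ of $\phi_2$, all disjoint from $R$, with the following properties.
\begin{enumerate}
\item We have $\bigl(9O_1+12f_1-\sum P_i\bigr)+\bigl(9O_2+12f_2-\sum Q_j\bigr)=0$ in $\Pic(S)$.
\item Let $M\subset\Pic(S)$ be generated by the $21$ classes $f_1,f_2,O_1,O_2,P_i,Q_j$. The image of $M$ in $\Pic(S)/p$ has dimension $20$, and the intersection form on this image has a one-dimensional radical.
\end{enumerate}
Given a prime $\ell\neq p$, one can also arrange that the image of $M$ in $\Pic(S)/\ell$ has dimension at most $19$.
\end{pr}

Properties (1) and (2) imply that $M$ has rank $20$. We choose the sections of $\phi_1$ in characteristic zero, and the sections of $\phi_2$ after reduction.

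\subsection{Characteristic zero}

\begin{lemma}\label{lem:complex}
There is a marked complex K3 surface $S_\CC$ of Picard number $19$ with a dominant rational map to the Kummer surface of an abelian surface isogenous to $E\times E$, where $E$ is an elliptic curve with transcendental $j$-invariant.
\end{lemma}
\begin{proof}
Embed $\Lambda_0$ primitively in the K3 lattice \cite[Corollary 2.9]{Morrison}. Its complement $T_0$ has signature $(2,15)$. For a hyperbolic sublattice $\Lambda\supset\Lambda_0$ of the K3 lattice, consider the condition
\begin{equation}\label{eq:star}
\text{every }e\in\Lambda\text{ with }\bar e^{\,2}\geq-2\text{ lies in }\Lambda_0.
\end{equation}

{\it Step $1$. Choice of the surface.} Let $\Pi\subset T_0\otimes\RR$ be a positive plane. If \eqref{eq:star} fails for the lattice $\Pi^\perp$, then $\Pi$ is orthogonal to a vector $e'\in T_0^\vee$ with $-2\leq e'^2<0$, namely the projection of an offending $e$. Such vectors define a locally finite collection of hypersurfaces in the space of positive planes. Hence \eqref{eq:star} holds for some rational $\Pi$.

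Let $T$ be the span of $\Pi$ and an isotropic vector of $T_0$. It is an isotropic rational quadratic space of signature $(2,1)$. The lattice $\Lambda=T^\perp$ has rank $19$ and satisfies \eqref{eq:star}. Let $S_\CC$ be a K3 surface whose period is very general in $T\otimes\CC$, so that $\Pic(S_\CC)=\Lambda$.

By \cite[Corollary 6.4]{Morrison}, there is a rational map of degree $2$ from $S_\CC$ to the Kummer surface of an abelian surface $A$ with the same transcendental lattice. Since $\hH^2(A,\QQ)$ is a split quadratic space and $T$ is isotropic, $\mathrm{NS}(A)$ is isotropic of rank $3$. So $A$ is isogenous to $E\times E$ for some elliptic curve $E$. The invariant $j(E)$ is transcendental because the period is very general.

{\it Step $2$. The marking.} By \eqref{eq:norms} and \eqref{eq:star}, a root $e\in\Lambda$ with $(e\cdot f_1)(e\cdot f_2)\leq0$ has the form $\pm r+af_i$. In particular, the only roots orthogonal to $f_1+f_2$ are $\pm r$. After acting by the Weyl group and by $\pm1$, we may assume that $f_1+f_2$ is nef and that $r$ is effective. Then $r$ is the class of a smooth rational curve. No root has intersection numbers of opposite signs with $f_1$ and $f_2$, so both classes are nef. They are primitive and isotropic, so they define elliptic fibrations. The only roots of $f_i^\perp/f_i$ are $\pm r$, which gives the condition on reducible fibers.
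\end{proof}

We fix $S_\CC$ and put $\Lambda=\Pic(S_\CC)$.

\begin{lemma}\label{lem:side1}
There are sections $O_1,P_1,\dots,P_8$ of $\phi_1$, disjoint from $R$, such that
\begin{enumerate}
\item the classes $f_1,f_2,O_1,P_1,\dots,P_8$ are linearly independent,
\item the class $N=9O_1+12f_1-\sum P_i$ is orthogonal to $f_2$, and
\item $N\cdot b'=-1$ for some $b'\in\Lambda$ orthogonal to $\Lambda_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
The discriminant group of a non-degenerate primitive sublattice of rank $n$ in the K3 lattice is generated by $22-n$ elements. If $n\geq12$, its Gram matrix therefore has an elementary divisor equal to $1$, so the sublattice contains two vectors with product $1$.

Apply this twice inside the negative definite lattice $\Lambda'=\Lambda\cap\Lambda_0^\perp$, which has rank $14$. We get vectors with $a\cdot b=a'\cdot b'=1$ and $\langle a,b\rangle\perp\langle a',b'\rangle$. Choose linearly independent $y_1,\dots,y_8\in\Lambda'$ orthogonal to all four. For an integer $m$, put
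\[
z_0=mb,\quad z_1=y_1+2mb,\quad z_2=y_2+2mb,\quad z_3=y_3+mb+a,\quad z_4=y_4+a',
\]
and $z_i=y_i$ for $5\leq i\leq8$. Then $9z_0^2-\sum_{i\geq1}z_i^2=c-2m$, where $c$ is even and independent of $m$. Choose $m$ so that this number is $26$.

For $z\in\Lambda'$, the class $P(z)=s_1+z-\frac{z^2}{2}f_1$ is a section of $\phi_1$ by Lemma \ref{lem:sections}. Set $O_1=P(z_0)$ and $P_i=P(z_i)$. Then
\[
N\cdot f_2=26-\Bigl(9z_0^2-\sum_{i\geq1}z_i^2\Bigr)=0,\qquad N\cdot b'=-a'\cdot b'=-1.
\]
To prove (1), project a linear relation first to the span of the $y_i$ and then to $\Lambda_0\otimes\QQ$.
\end{proof}

\subsection{Reduction modulo \texorpdfstring{$p$}{p}}

\begin{proof}[Proof of Proposition \ref{pr:config}]
{\it Step $1$. The surface.} Spread out the data of Lemma \ref{lem:complex}, together with generators of $\Lambda$, over a finitely generated subring $B\subset\CC$. After localizing $B$, all geometric fibers are marked K3 surfaces. The map $j(E)\colon\Spec B\to\bA^1_\ZZ$ is dominant, so its image contains the non-vanishing locus of some non-zero polynomial in $\ZZ[j]$. There are at least $\lfloor p/12\rfloor$ supersingular $j$-invariants in characteristic $p$. So for all large $p$, there is an $\overline{\FF}_p$-point of $\Spec B$ at which $E$ is supersingular. Let $S$ be the fiber at this point.

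The second $\ell$-adic cohomology of $S$ is spanned by $\Lambda$ and by classes pulled back from the Kummer surface, because this holds for $S_\CC$. The cohomology of the Kummer surface is now spanned by algebraic classes. Hence $S$ has Picard number $22$.

We take $p>3$ so large that it does not divide the discriminant of $\Lambda$, and that the eleven classes of Lemma \ref{lem:side1}(1) remain independent in $\Lambda/p$. Let $V$ be their span in $\Lambda/p\subset\Pic(S)/p$. The classes $O_1$ and $P_i$ are sections on $S$ by Lemma \ref{lem:sections}.

{\it Step $2$. Linear algebra modulo $p$.} Let $L=r^\perp\subset\Pic(S)$, a lattice of rank $21$. The radical of $\Pic(S)/p$ meets $\Lambda/p$ trivially, so it has dimension $2$ by (K3). It is also the radical of $L/p$. Choose a hyperplane $H\subset L/p$ that contains the image of $\Lambda\cap L$ but does not contain the radical. Then $H$ has dimension $20$ and a one-dimensional radical.

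Since $\dim V=11$, there is a vector $w_0\in H\smallsetminus V$ orthogonal to $f_2$ and $N$. Since $V$ is not orthogonal to $f_2$, there are $w_1,\dots,w_8\in H$ orthogonal to $f_2$ with
\[
H=V\oplus\langle w_0,w_1,\dots,w_8\rangle.
\]
The map $(f_2,N)\colon L\to\ZZ^2$ is surjective, as one sees by evaluating it on $s_2$ and $b'$. So we can lift $w_0,\dots,w_8$ to $L$ in a way that preserves these orthogonality relations. If a prime $\ell\neq p$ is given, we multiply $w_1$ by $\ell$. Put $w_9=N-w_1-\dots-w_8$.

{\it Step $3$. The sections of $\phi_2$.} Let $O$ be a section of $\phi_2$ disjoint from $R$, and let $w\in L\cap f_2^\perp$. By Lemma \ref{lem:sections},
\[
O[w]=O+w-\Bigl(O\cdot w+\frac{w^2}{2}\Bigr)f_2
\]
is another such section. We have $s_2[mb']\cdot N=s_2\cdot N-m$. So there is a section $O_2=s_2[mb']$ with
\begin{equation}\label{eq:O2}
O_2\cdot N=-12-\frac12\sum_{j=1}^9w_j^2.
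\end{equation}
The section $O_2[w_0]$ also satisfies \eqref{eq:O2}. Both reduce into $H$, and at least one of them does not reduce into $V\oplus\langle w_1,\dots,w_8\rangle$. We rename that one $O_2$, and set $Q_j=O_2[w_j]$ for $1\leq j\leq9$.

Equation \eqref{eq:O2} gives $\sum Q_j=9O_2+12f_2+N$, which is (1). The group $M$ is generated by the twenty classes $f_1,f_2,O_1,P_1,\dots,P_8,O_2,w_1,\dots,w_8$. They reduce to a basis of $H$, which proves (2). If $\ell$ was given, one of them is divisible by $\ell$, which proves the last assertion.
\end{proof}

\subsection{Chern classes on the nodal model}
From now on we fix data as in Proposition \ref{pr:config}. We also fix a finite field $k$ over which these data and all of $\Pic(S)$ are defined, and we enlarge $k$ freely. Let $S\to D$ be the contraction of $R$. The surface $D$ has one singular point $z$, of type $A_1$, and it has trivial dualizing sheaf. It is the Weierstrass model of both $(\phi_1,O_1)$ and $(\phi_2,O_2)$. We view $M$ as a subgroup of $\Pic(D)$.

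\begin{lemma}\label{lem:chern}
Let $\Omega^1_D$ be the sheaf of K\"ahler differentials. Then $\hH^0(D,\Omega^1_D)=\hH^2(D,\Omega^1_D)=0$, and the Chern class map $M\otimes k\to\hH^1(D,\Omega^1_D)$ is an isomorphism.
\end{lemma}
\begin{proof}
The sheaf $\Omega^1_D$ has projective dimension at most $1$ and is locally free away from $z$, so it is torsion-free. Hence $\hH^0(\Omega^1_D)\subset\hH^0(\Omega^1_S)=0$. Vector fields on $D$ preserve the ideal of $z$, so they lift to its blow-up $S$ and vanish by (K1). Serre duality then gives $\hH^2(\Omega^1_D)=0$. The conormal sequence shows that $\chi(\Omega^1_D)$ depends only on the divisor class of $D$ in \eqref{eq:bundle}. This class contains smooth K3 surfaces, so $\hH^1(\Omega^1_D)$ has dimension $20$.

It remains to prove injectivity. The cup product on $\hH^1(S,\Omega^1_S)$ computes intersection numbers modulo $p$, so the kernel is contained in the radical of $M\otimes k$. By Proposition \ref{pr:config}(2), this radical is spanned by a single line bundle $\cM$ on $D$, whose class is not divisible by $p$ in $\Pic(S)$.

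Suppose that $c_1(\cM)=0$ in $\hH^1(\Omega^1_D)$. Then $\cM$ has a connection $\cM\to\cM\otimes\Omega^1_D$. Pull it back to $S$. Its curvature is a global $2$-form on $S$ that is locally the pullback of a K\"ahler $2$-form on $D$. The differential of $S\to D$ has rank at most $1$ along $R$, so the curvature vanishes at the points of $R$. Since $\Omega^2_S$ is trivial, the curvature is zero. Therefore $c_1(\cM)=0$ in $\hH^2_{\dR}(S)$, which contradicts (K2).
\end{proof}

\begin{rem}
It is essential here to work on $D$ rather than on $S$. The classes of $M$ and $R$ span $\hH^1(S,\Omega^1_S)$, and the class of $\cM$ is orthogonal to all of them, so it vanishes in that space. This is the superspecial phenomenon studied by Ogus \cite[\S2]{Ogus}.
\end{rem}

\section{Deformation to characteristic zero}

\subsection{The closed fiber}

\begin{construction}\label{con:Z}
Embed $D$ in the bundle \eqref{eq:bundle} using $(\phi_1,O_1)$, and blow up the curves $P_1,\dots,P_8$ one after another. These curves are Cartier divisors in the smooth locus of $D$. So at each step the strict transform of $D$ is isomorphic to $D$ and is anticanonical, and we take the next center inside it. Call the resulting threefold $Y_1$. Define $Y_2$ in the same way from $(\phi_2,O_2)$ and $Q_1,\dots,Q_9$. Let $Z=Y_1\cup_DY_2$ be the proper $k$-scheme obtained by gluing along $D$.
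\end{construction}

The threefolds $Y_1$ and $Y_2$ are smooth and projective, with Picard numbers $10$ and $11$. By the projective bundle and blow-up formulas,
\begin{equation}\label{eq:Y}
\rR\Gamma(Y_i,\cO)=k,\qquad\rR\Gamma(Y_i,\Omega^1)=\Pic(Y_i)\otimes k[-1].
\end{equation}
The obvious bases of the two Picard groups restrict on $D$ to $f_1,3O_1,P_i$ and to $f_2,3O_2,Q_j$. The two normal bundles of $D$ are inverse to each other by Proposition \ref{pr:config}(1).

We can therefore glue $\cO_{Y_1}(D)$ and $\cO_{Y_2}(-D)$ to a line bundle $\cL$ on $Z$. Extending the equations of $D$ in $Y_1$ and $Y_2$ by zero gives sections $x$ of $\cL$ and $y$ of $\cL^{-1}$ with $xy=0$. Equivalently, we have a morphism
\[
Z\to\cA_0=\bigl[\Spec k[x,y]/(xy)\big/\Gm\bigr],
\]
where $x$ and $y$ have opposite weights $\pm1$. This morphism is smooth away from $z$. At $z$, trivialize $\cL$ and lift three generators $u,v,w$ of the maximal ideal of $\cO_{D,z}$. For a suitable choice we get
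\begin{equation}\label{eq:localZ}
\widehat{\cO}_{Z,z}=k[[x,y,u,v,w]]/(xy,\ \alpha x+\beta y+uv+w^2),
\end{equation}
where $\alpha$ and $\beta$ are units. So $Z\to\cA_0$ is a flat local complete intersection morphism. Its cotangent complex is a sheaf $\Omega$ of projective dimension at most $1$. Away from $z$, this is the usual sheaf of logarithmic differentials.

The scheme $Z$ is Gorenstein. Its dualizing sheaf restricts on $Y_i$ to $\omega_{Y_i}(D)\simeq\cO_{Y_i}$, and $\hH^0(\cO_D)=k$, so $\omega_Z\simeq\cO_Z$. The sequence
\begin{equation}\label{eq:MV}
0\to\cO_Z\to\cO_{Y_1}\oplus\cO_{Y_2}\to\cO_D\to0
\end{equation}
shows that $\rR\Gamma(Z,\cO_Z)=k\oplus k[-3]$.

\begin{pr}\label{pr:ext}
The space $\Ext^j(\Omega,\cO_Z)$ is one-dimensional for $j=1$ and zero for $j\neq1$.
\end{pr}
\begin{proof}
By Serre duality, it is enough to show that $\rR\Gamma(Z,\Omega)=k[-2]$. The derived restrictions of $\Omega$ to $Y_i$ and to $D$ are the cotangent complexes of $Y_i\to[\bA^1/\Gm]$ and of $D\to B\Gm$. They are sheaves, and they fit into compatible residue sequences
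\[
0\to\Omega^1_{Y_i}\to\Omega|_{Y_i}\to\cO_D\to0,\qquad0\to\Omega^1_D\to\Omega|_D\to\cO_D\to0.
\]
The boundary map of the first sequence sends $1$ to $\pm c_1(\cO_{Y_i}(D))$. Tensoring \eqref{eq:MV} with $\Omega$ and applying the snake lemma, we obtain exact sequences
\[
0\to\Omega'\to\Omega^1_{Y_1}\oplus\Omega^1_{Y_2}\to\Omega^1_D\to0,\qquad0\to\Omega'\to\Omega\to\cO_D\to0.
\]

By \eqref{eq:Y} and Lemma \ref{lem:chern}, the cohomology of $\Omega'$ is concentrated in degree $1$. There it is the kernel of the surjection $(\Pic Y_1\oplus\Pic Y_2)\otimes k\to M\otimes k$, so it has dimension $21-20=1$. The boundary map $\hH^0(\cO_D)\to\hH^1(\Omega')$ is non-zero, because the class of $D$ is non-zero in $\Pic(Y_1)\otimes k$. Hence it is an isomorphism. The only remaining contribution to the cohomology of $\Omega$ is $\hH^2(\cO_D)=k$.
\end{proof}

\subsection{The family}
Put $W=W(k)$.

\begin{cor}\label{cor:family}
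There is a proper flat formal scheme $\fZ$ over $\Spf W[[q]]$ with closed fiber $Z$, together with a lift of $(\cL,x,y)$ that satisfies $xy=q$. Away from $z$, the induced morphism from $\fZ$ to the formal completion of $\cA=[\Spec W[x,y]/\Gm]$ along $\cA_0$ is smooth.
\end{cor}
\begin{proof}
The stack $\cA$ is flat over $W[q]$ via $q=xy$. Let $\cA_n$ be its reduction modulo $(p,q)^{n+1}$. Suppose that $Z\to\cA_0$ has been lifted to a flat morphism $Z_n\to\cA_n$. By \cite[Theorem 1.4]{Olsson}, the obstruction to a flat lift over $\cA_{n+1}$ lies in
\[
\Ext^2(\Omega,\cO_Z)\otimes_k(p,q)^{n+1}/(p,q)^{n+2}.
\]
This group vanishes by Proposition \ref{pr:ext}. We take $\fZ$ to be the colimit of the $Z_n$.
\end{proof}

By \eqref{eq:localZ} and flatness, the completed local ring of $\fZ$ at $z$ is a hypersurface in $W[[x,y,u,v,w]]$. Since $p$ is odd, the Morse lemma with parameters lets us change $u,v,w$ so that
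\begin{equation}\label{eq:local}
\widehat{\cO}_{\fZ,z}=W[[x,y,u,v,w]]/\bigl(G(x,y)+uv+w^2\bigr).
\end{equation}
Here $G(0,0)\in pW$, and the partial derivatives $G_x$ and $G_y$ are units.

\begin{lemma}\label{lem:nonzero}
We have $G(0,0)\neq0$.
\end{lemma}
\begin{proof}
The loci $\{y=0\}$, $\{x=0\}$ and $\{x=y=0\}$ in $\fZ$ are flat formal lifts of $Y_1$, $Y_2$ and $D$ to $W$. By \eqref{eq:Y}, every line bundle on $Y_i$ lifts. So the lift of $D$ algebraizes to a projective $W$-scheme $\mathcal D$, and all line bundles in $3M$ extend to $\mathcal D$. These line bundles remain independent on the geometric generic fiber. Indeed, $M$ contains $f_1+f_2$, so it is non-degenerate by the Hodge index theorem.

Suppose that $G(0,0)=0$. Then by \eqref{eq:local} the generic fiber of $\mathcal D$ has exactly one singular point, of type $A_1$. Its minimal resolution is a K3 surface in characteristic zero. The classes from $3M$ and the exceptional curve show that this surface has Picard number at least $21$, which is impossible.
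\end{proof}

\subsection{The nodal fiber}
At the origin, the two series $G$ and $xG_x-yG_y$ vanish modulo $p$ and have invertible Jacobian. By Hensel's lemma, they have a common zero $(x_0,y_0)\in(pW)^2$. The second equation shows that $x_0$ is a unit multiple of $y_0$. Both are non-zero by Lemma \ref{lem:nonzero}.

Put $q_0=x_0y_0$. Let $\fX$ be the fiber of $\fZ$ at $q=q_0$, which is a proper flat formal $W$-scheme. Let $X_0$ be its rigid-analytic generic fiber, and let $U\subset X_0$ be the open subspace of points that specialize to $z$.

\begin{pr}\label{pr:node}
The space $X_0$ is smooth outside $U$, and
\[
U\simeq\Bigl\{uv+w^2+\frac{(x-x_0)^2}{x}=0,\quad|q_0|<|x|<1,\quad|u|,|v|,|w|<1\Bigr\}.
\]
In particular, $X_0$ has exactly one singular point $o$, and it is a node. The first-order deformation $q=q_0+\epsilon$ of $X_0$ is non-trivial at $o$.
\end{pr}
\begin{proof}
Away from $z$, the formal scheme $\fX$ is locally smooth over $\{xy=q_0\}$. This gives the first assertion.

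Let $A=W[[x,y]]/(xy-q_0)$, and consider the element
\[
h=x-2x_0+\frac{x_0}{y_0}\,y=\frac{(x-x_0)^2}{x}\in A.
\]
Its reduction is a non-zero-divisor of colength $2$ in $A/p$. So $A/h$ is free of rank $2$ over $W$, and its generic fiber is the double point $x=x_0$. By the choice of $(x_0,y_0)$, the function $G(x,q_0/x)$ vanishes to order two at $x_0$. Hence $G=\varepsilon h$ for some $\varepsilon\in A$. Comparing linear terms modulo $p$ shows that $\varepsilon$ is a unit. After enlarging $k$ it is a square. Rescaling $u,v,w$ by its square root in \eqref{eq:local} gives the description of $U$.

Finally, replacing $q_0$ by $q_0+\epsilon$ changes the equation \eqref{eq:local} by $\epsilon G_y/x$, and $G_y/x$ does not vanish at $o$.
\end{proof}

This completes the proof of Theorem \ref{thm:family-intro}.

\begin{construction}\label{con:X}
Extend scalars to $K=W[1/p](\sqrt{-x_0})$. On a small neighborhood of $o$, the function $\xi=(x-x_0)/\sqrt{-x}$ is defined, and $X_0$ has the equation
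\[
uv+(w-\xi)(w+\xi)=0.
\]
Blow up the ideal $(u,w-\xi)$ in this neighborhood. This does not change the complement of $o$, so it glues to a proper morphism $\pi\colon X\to X_0$. The space $X$ is a smooth proper rigid-analytic threefold over $K$. The fiber $C=\pi^{-1}(o)$ is a projective line with normal bundle $\cO(-1)^{\oplus2}$.
\end{construction}

\section{Cohomology of the small resolution}

We now prove that the threefold $X$ of Construction \ref{con:X} has the properties stated in Theorem \ref{thm:main}.

\subsection{Hodge numbers}
The comparison of tangent sheaves used here is that of Friedman \cite{Friedman86}.

\begin{pr}\label{pr:hodge}
The canonical bundle of $X$ is trivial, and $\rR\Gamma(X,T_X)=0$. The only non-zero Hodge numbers of $X$ are $h^{0,0}=h^{3,0}=h^{0,3}=h^{3,3}=1$. The de Rham and $p$-adic \'etale Betti numbers of $X$ are $1,0,0,2,0,0,1$.
\end{pr}
\begin{proof}
Since $\rR\Gamma(Z,\cO_Z)=k\oplus k[-3]$, base change gives $\rR\Gamma(X_0,\cO)=K\oplus K[-3]$. Since $\hH^1(\cO_Z)=0$, a trivialization of $\omega_Z$ lifts to $\fX$. A node is a rational singularity and $\pi$ is an isomorphism in codimension one. So $\rR\Gamma(X,\cO_X)=K\oplus K[-3]$ and $\Omega^3_X\simeq\cO_X$.

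The relative differentials of $\fX$ over $[\{xy=q_0\}/\Gm]$ form a perfect complex on $\fX$. Its special fiber is $\Omega$. Its generic fiber is $\Omega^1_{X_0}$, because $q_0\neq0$. By Proposition \ref{pr:ext} and base change,
\[
\rR\mathrm{Hom}(\Omega^1_{X_0},\cO_{X_0})=K[-1].
\]
The sheaf $\mathcal{E}xt^1(\Omega^1_{X_0},\cO)$ has length one and is supported at $o$, and the higher $\mathcal{E}xt$ sheaves vanish. So there is an exact triangle
\[
\rR\Gamma(X_0,T_{X_0})\to\rR\mathrm{Hom}(\Omega^1_{X_0},\cO_{X_0})\to\mathcal{E}xt^1(\Omega^1_{X_0},\cO)_o[-1].
\]
The second arrow is non-zero by the last assertion of Proposition \ref{pr:node}, hence an isomorphism. Thus $\rR\Gamma(X_0,T_{X_0})=0$.

We have $\pi_*T_X=T_{X_0}$ because $\pi$ is small. Moreover, $T_X|_C\simeq\cO(2)\oplus\cO(-1)^{\oplus2}$, and the conormal bundle of $C$ is $\cO(1)^{\oplus2}$. So the higher direct images of $T_X$ vanish by the theorem on formal functions. Therefore $\rR\Gamma(X,T_X)=0$.

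Since $\Omega^2_X\simeq T_X$, all cohomology of $\Omega^2_X$ vanishes. By Serre duality \cite{vdP}, so does all cohomology of $\Omega^1_X$. This determines the Hodge numbers. The Betti numbers follow from the degeneration and comparison theorems of \cite[Corollary 1.8]{Scholze}.
\end{proof}

\subsection{\texorpdfstring{$\ell$}{l}-adic cohomology}
Fix a prime $\ell\neq p$. Let $F$ be either $\QQ_\ell$ or, if $\ell$ is odd, $\FF_\ell$. All cohomology below is geometric and has coefficients in $F$, and we ignore Tate twists.

We regard our analytic spaces as Berkovich spaces. We use the base change, comparison and Poincar\'e duality theorems for cohomology with compact support \cite{Berkovich93}, and the nearby cycles of \cite{Berkovich94}. For $F=\QQ_\ell$, the arguments are to be applied to $\ZZ/\ell^n$ before passing to the limit. All groups that occur are then finite, and the vanishing statements about quadrics and Kummer sheaves hold up to a fixed power of $2$.

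\begin{lemma}\label{lem:tube}
Let $\widetilde U=\pi^{-1}(U)$. Then $\hH^i_c(\widetilde U)$ is one-dimensional for $i=5,6$ and zero otherwise.
\end{lemma}
\begin{proof}
Let $c$ be an element with $|c|<1$ in a complete algebraically closed extension of $K$. We first show that the affine quadric $\{uv+w^2=c\}$ has the same compactly supported cohomology as its intersection with the open unit ball. In the projective closure, the complement of this intersection is the generic fiber of a smooth formal scheme. Its special fiber is a projective quadric cone minus its vertex, which is an $\bA^1$-bundle over the conic at infinity. So restriction from this complement to the conic at infinity is an isomorphism on cohomology, and the claim follows.

Now let $g\colon U\to\mathcal B=\{|q_0|<|x|<1\}$ be the projection. By the claim and base change, $\rR g_!F$ is the pullback along $c=-(x-x_0)^2/x$ of the corresponding complex for the algebraic family of affine quadrics. The latter is computed in \cite[Expos\'e XII]{SGA7}. We get
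\[
\rR^4g_!F=F,\qquad\rR^2g_!F=j_!j^*\cK,
\]
and the other sheaves $\rR^ig_!F$ vanish. Here $\cK$ is the rank one Kummer sheaf attached to $\sqrt x$, and $j$ is the inclusion of $\mathcal B\smallsetminus\{x_0\}$.

On the open annulus $\mathcal B$, the sheaf $\cK$ has no compactly supported cohomology, while the constant sheaf has one-dimensional $\hH^1_c$ and $\hH^2_c$. Hence $\hH^i_c(U)$ is one-dimensional for $i=3,5,6$ and zero otherwise.

Since $\pi$ replaces a point by $\PP^1$, we have $\hH^i_c(\widetilde U)=\hH^i_c(U)$ for $i\neq2,3$, and there is an exact sequence
\[
0\to\hH^2_c(\widetilde U)\to\hH^2(C)\to\hH^3_c(U)\to\hH^3_c(\widetilde U)\to0.
\]
The map $\hH^2_c(\widetilde U)\to\hH^2(C)$ factors through $\hH^2(\widetilde U)$. This group is dual to $\hH^4_c(\widetilde U)=0$. So the middle map is an isomorphism of one-dimensional spaces, and the two outer terms vanish.
\end{proof}

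\begin{pr}\label{pr:etale}
Let $\rho_F$ be the dimension of the span of $\Pic(Y_1)$ and $\Pic(Y_2)$ in $\Pic(S)\otimes F$. Then $\hH^1(X)=0$, the space $\hH^2(X)$ has dimension $20-\rho_F$, and the Euler characteristic of $X$ is zero. In particular, the $\QQ_\ell$-Betti numbers of $X$ are $1,0,0,2,0,0,1$.
\end{pr}
\begin{proof}
We write $Z^\circ$, $Y_i^\circ$ and $D^\circ$ for the complements of $z$. The closed subspace $X^\circ=X\smallsetminus\widetilde U$ is the generic fiber of the open formal subscheme of $\fX$ with special fiber $Z^\circ$. By Lemma \ref{lem:tube}, the spaces $X$ and $X^\circ$ have the same Euler characteristic and the same cohomology in degrees at most $3$.

This open formal subscheme is locally smooth over $\{xy=q_0\}$. So its sheaves of nearby cycles are $F_{Z^\circ}$ in degree $0$ and $F_{D^\circ}$ in degree $1$. We have $\chi(Y_1)=22$, $\chi(Y_2)=24$ and $\chi(D)=23$, which gives
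\[
\chi(X^\circ)=\chi(Z^\circ)-\chi(D^\circ)=\chi(Y_1)+\chi(Y_2)-2\chi(D)=0.
\]

Since $D^\circ=S\smallsetminus R$, we have $\hH^1(D^\circ)=0$ and $\hH^2(D^\circ)=\hH^2(S)/\langle r\rangle$. The subspace $r^\perp\subset\Pic(S)\otimes F$ injects into this quotient, because $r^2=-2$ is invertible in $F$. We also have $\hH^1(Y_i^\circ)=0$ and $\hH^2(Y_i^\circ)=\Pic(Y_i)\otimes F$. By the Mayer--Vietoris sequence, $\hH^1(Z^\circ)=0$, and $\hH^2(Z^\circ)$ has dimension $21-\rho_F$. The spectral sequence of nearby cycles now gives
\[
0\to\hH^1(X^\circ)\to\hH^0(D^\circ)\to\hH^2(Z^\circ)\to\hH^2(X^\circ)\to0.
\]
The class $c_1(\cL)\in\hH^2(Z^\circ)$ is non-zero, as one sees on $Y_1^\circ$. It vanishes on $X^\circ$, where the section $x$ trivializes $\cL$. So the middle map is non-zero, which proves the assertions about $\hH^1$ and $\hH^2$.

For $F=\QQ_\ell$ we have $\rho_F=20$, since $M$ has rank $20$. The remaining Betti numbers follow from Poincar\'e duality and the Euler characteristic.
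\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Properties (1) and (2) are contained in Propositions \ref{pr:hodge} and \ref{pr:etale}. For any one of our threefolds, $\rho_{\FF_\ell}=20$ for almost all $\ell$, so $\hH^2_{\et}(X_{\CC_p},\FF_\ell)=0$ for almost all $\ell$. On the other hand, given an odd prime $\ell\neq p$, the last assertion of Proposition \ref{pr:config} produces a threefold with $\hH^2_{\et}(X_{\CC_p},\FF_\ell)\neq0$. Hence there are infinitely many isomorphism classes over $\CC_p$.
\end{proof}

\end{document}
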